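\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Id}{\operatorname{Id}}
\begin{document}
\title[Heat flow and stripes]{Heat flow out of a set and the optimality of stripes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the Laplace transform of the heat content of a set in a closed
manifold of non-negative Ricci curvature in terms of its perimeter. The bound
is sharp for every value of the spectral parameter, and on a flat torus only
equally spaced stripes attain it. This proves, in every dimension and with no
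restriction on the coupling, the conjectured optimality of stripes for the
sharp interface Ohta--Kawasaki energy at equal volume fractions. It also
determines the ground states for screened Coulomb, Riesz, and thin film dipolar
repulsion. For the Ohta--Kawasaki energy we show further that stripes remain
optimal on an interval of volume fractions which depends only on the dimension.\\
Subject classification: 49Q20; 58J35; 82B24; 82D60
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The setting}
Throughout, $M$ is a closed connected Riemannian manifold of dimension $d\ge2$
with $\Ric\ge0$. The main example is a flat torus $\R^d/\Gamma$, and we identify
objects on a torus with their periodic lifts to $\R^d$. Our sign convention is
$\Delta=\Div\nabla$. Let $\Omega\subset M$ be a set of finite perimeter $P$. No
further regularity is assumed, and null sets are ignored. Put
$$
f:=1_\Omega-1_{M\setminus\Omega}\quad\text{and}\quad p:=P/|M|\,.
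$$
The derivative $Df$ is a measure of total variation $2P$. We call $p$ the
\emph{interface density}.

\subsection{Heat content}
Let $K$ be the heat kernel of $M$. The \emph{heat content of $\Omega$ in $M$} is
$$
\beta_\Omega(t):=\int_\Omega\int_\Omega K(x,\tilde x;t)\,dx\,d\tilde x\,.
$$
No condition is imposed on $\partial\Omega$. For smooth $\Omega$, van den Berg
and Gilkey \cite{BG} showed that $\beta_\Omega(t)$ nevertheless has a full
expansion as $t\downarrow0$ in local invariants of $\partial\Omega$. They found
the first universal coefficients from a half circle in a circle, from its
products with closed manifolds, and from warped products. In flat space the
expansion begins
\begin{equation}\label{eqn-1.a}
|\Omega|-\beta_\Omega(t)=\frac{P\,t^{1/2}}{\sqrt\pi}
-\frac{t^{3/2}}{12\sqrt\pi}\int_{\partial\Omega}
\{(\operatorname{tr}L)^2+2|L|^2\}+o(t^{3/2}),
\end{equation}
where $L$ is the second fundamental form; see \cite{AMM}. Thus, for a given
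perimeter, bending the boundary reduces the initial loss of heat. We shall
prove a global form of this statement, in which the product examples of
\cite{BG} are extremal. It concerns the Laplace transform
$$
I_\lambda(\Omega):=\int_0^\infty e^{-\lambda t}
\bigl\{|M|-4(|\Omega|-\beta_\Omega(t))\bigr\}dt
=\langle f,(\lambda-\Delta)^{-1}f\rangle_{L^2},\qquad\lambda\ge0\,.
$$
Here $I_0(\Omega)=\|f\|_{\dot H^{-1}}^2$ if $|\Omega|=\frac12|M|$, and
$I_0(\Omega)=\infty$ otherwise.

\subsection{The one-dimensional model}
Let $p>0$ and $|m|<1$. A subset of $\R^d$ is \emph{lamellar of type $(p,m)$} if
a rigid motion carries it to
$$
\{x:\ x_1\in(0,(1+m)/p)+(2/p)\Z\}\,.
$$
Its interface density is $p$, and $f$ has mean value $m$. Such a set exists in
$\R^d/\Gamma$ exactly when the dual lattice
$\Gamma^*=\{\xi:\xi\cdot\Gamma\subset\Z\}$ contains a vector of length $p/2$.
Solving $\lambda v-v''=f$ shows that for type $(p,0)$ the value of $I_\lambda$
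per unit volume is
$$
J_\lambda(p):=\frac1\lambda\Bigl(1-\frac{2p}{\sqrt\lambda}
\tanh\frac{\sqrt\lambda}{2p}\Bigr)\quad(\lambda>0),\qquad
J_0(p):=\frac1{12p^2}\,.
$$
We also set $J_\lambda(0):=1/\lambda\in(0,\infty]$. Section~\ref{sect-2} is
devoted to the following inequality.

\begin{theorem}\label{thm-1.1}
Let $P>0$ and $\lambda\ge0$. Then $I_\lambda(\Omega)\ge|M|J_\lambda(p)$. For
$\lambda>0$ this reads
$$
\lambda\int_0^\infty e^{-\lambda t}\bigl(|\Omega|-\beta_\Omega(t)\bigr)dt
\le\frac P{2\sqrt\lambda}\tanh\frac{\sqrt\lambda\,|M|}{2P}\,.
$$
If $M$ is a flat torus, equality holds for a given $\lambda\ge0$ if and only if
$\Omega$ is lamellar of type $(p,0)$.
\end{theorem}

\subsection{Competing interactions}
One and the same set is extremal for every $\lambda$, in the spirit of the
universal optimality of Cohn and Kumar \cite{CK}. We may therefore integrate in
$\lambda$. Let $\sigma>0$, and let $\nu\ne0$ be a positive measure on
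$[0,\infty)$ with $\int(1+\lambda)^{-3/2}d\nu<\infty$. Put $c_\lambda:=0$ for
$\lambda\le1$ and $c_\lambda:=1/\lambda$ for $\lambda>1$. Define
\begin{align*}
\cE(\Omega)&:=\sigma P+\int\{I_\lambda(\Omega)-c_\lambda|M|\}\,d\nu(\lambda),\\
E(p)&:=\sigma p+\int\{J_\lambda(p)-c_\lambda\}\,d\nu(\lambda)\,.
\end{align*}
The term $c_\lambda$ removes a self-energy which does not depend on $\Omega$.
The energy $\cE$ sets surface tension against an isotropic repulsion. Up to
normalization, it includes the following models.
\begin{enumerate}
\item If $\nu=\delta_0$, the repulsion is the Coulomb interaction. Then $\cE$ is
the sharp interface Ohta--Kawasaki energy \cite{OK} of a symmetric diblock
copolymer.
\item If $\nu=\delta_\lambda$ with $\lambda>0$, it is the screened Coulomb
(Yukawa) interaction.
\item If $d\nu=\lambda^{(q-d)/2}d\lambda$ with $d-2<q<d+1$, its kernel is
$|x-\tilde x|^{-q}$.
\item If $d\nu=\pi^{-1}\lambda^{-1/2}(1-\cos(h\sqrt\lambda))d\lambda$, its symbol
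is $(1-e^{-h|\xi|})/|\xi|$. For $d=2$ this is the dipolar energy of a
perpendicularly magnetized film of thickness $h$.
\end{enumerate}

Such energies have long been expected to have periodic stripes as their ground
states when the two phases play symmetric roles; see \cite{SA,GLL,ACO}. In one
dimension, periodicity goes back to M\"uller \cite{Mu} and to Giuliani, Lebowitz
and Lieb \cite{GLL}. For the Coulomb interaction in higher dimensions, Choksi
\cite{Ch} found the scaling of the minimal energy, and Alberti, Choksi and Otto
\cite{ACO} showed that minimizers distribute their energy uniformly. Stripes have
been shown to be global minimizers when the repulsion is a small perturbation of
the perimeter \cite{ST,AFM}, and in thin domains \cite{MS}. In large domains they
were obtained by Giuliani and Seiringer \cite{GS} on a lattice, and by Daneri and
Runa for an anisotropic \cite{DR1} and an isotropic \cite{DR2} continuum model.
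These last results require a rapidly decaying kernel and a surface tension close
to its critical value. The next two theorems, proved in Section~\ref{sect-3},
need neither condition.

\begin{theorem}\label{thm-1.2}
The function $E$ has a unique minimizer $p_*\in[0,\infty)$, and $p_*>0$ if and
only if
$$
\sigma<\sigma_c:=2\int\lambda^{-3/2}d\nu(\lambda)\in(0,\infty]\,.
$$
Every $\Omega\subset M$ satisfies $\cE(\Omega)\ge|M|E(p_*)$. Let $M$ be a flat torus.
\begin{enumerate}
\item If $\sigma<\sigma_c$, equality holds exactly for the lamellar sets of type
$(p_*,0)$. In particular, these are the only minimizers on $\R^d/L\Z^d$ whenever
$L$ is a multiple of the period $2/p_*$.
\item If $\sigma\ge\sigma_c$, equality holds exactly for $\Omega=\emptyset$ and
$\Omega=M$.
\end{enumerate}
\end{theorem}

If a large torus does not fit the period, the same pattern still appears around
most points.

\begin{theorem}\label{thm-1.3}
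Let $\sigma<\sigma_c$.
\begin{enumerate}
\item On $\R^d/L\Z^d$ one has $L^{-d}\inf\cE\to E(p_*)$ as $L\to\infty$.
\item Let $\Omega_i$ be subsets of $d$-dimensional flat tori $M_i$ with
$\cE(\Omega_i)/|M_i|\to E(p_*)$. Let $S$ range over the lamellar sets of type
$(p_*,0)$. Then for every $R>0$,
$$
\lim_{i\to\infty}\frac1{|M_i|}\int_{M_i}
\inf_S|(\Omega_i\triangle S)\cap B_R(x)|\,dx=0\,.
$$
\end{enumerate}
\end{theorem}

\subsection{Unequal volume fractions}
If $f$ is constrained to have mean value $m$, the Ohta--Kawasaki energy is
$$
\cE_m(\Omega):=\sigma P+\|f-m\|_{\dot H^{-1}}^2\,.
$$
For $|m|$ close to $1$, small round droplets do better than stripes. In
Section~\ref{sect-4} we show that the lamellar phase occupies an interval around
$m=0$. The interval depends neither on $\sigma$ nor on the torus.

\begin{theorem}\label{thm-1.4}
There is $m_0=m_0(d)\in(0,1)$ with the following property. Let $M$ be a flat
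torus and let $f$ have mean value $m$ with $|m|\le m_0$. Then
$$
P^2\,\|f-m\|_{\dot H^{-1}}^2\ge\tfrac1{12}(1-m^2)^2|M|^3,
$$
with equality if and only if $\Omega$ is lamellar. Consequently
$$
\cE_m(\Omega)\ge\tfrac32\sigma p_m|M|\quad\text{where}\quad
p_m:=\bigl((1-m^2)^2/(6\sigma)\bigr)^{1/3},
$$
with equality exactly for the lamellar sets of type $(p_m,m)$.
Theorem~\ref{thm-1.3} holds for $\cE_m$, with $\frac32\sigma p_m$ in place of
$E(p_*)$ and with type $(p_m,m)$.
\end{theorem}

\subsection{Universal examples}
Two features of the proof have parallels in \cite{BG}. The first is to let heat cross
$\partial\Omega$ freely. The potential $v=(\lambda-\Delta)^{-1}f$ is then $C^1$
across the interface, so Bochner's formula can be integrated over $M$ with no
boundary term, however rough $\Omega$ may be. The second is to write down a local
expression with undetermined universal coefficients and to fix them on examples.
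Our coefficients are two functions of $|\nabla v|$. One is read off from the half
circle. The other is chosen to cancel the term linear in the mean curvature,
which products do not detect but warped products do. What is left is a sum of
non-negative terms. It plays the part of the curvature integral in
Equation~\eqref{eqn-1.a}, but the resulting formula is exact.

Bounding an interfacial energy by the divergence of a function of a gradient is a
device used by Jin and Kohn \cite{JK}. Bochner identities weighted by functions of
$|\nabla v|$ are also well known; see for instance \cite{AM}. The case $\lambda=0$
of Theorem~\ref{thm-1.1} may be compared with P\'olya's lower bound \cite{Po} for
the torsional rigidity of a convex domain.

\begin{remark}\rm
We do not treat diffuse interfaces or lattice models, and we do not identify the
exact minimizer on a torus which does not fit the period. The constant $m_0$ comes
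from a compactness argument and is not explicit. The kernels of \cite{DR1,DR2} are
cut off at the origin and are not of the form considered here. We leave open
whether stripes maximize $|\Omega|-\beta_\Omega(t)$ for a given perimeter at each
fixed $t$.
\end{remark}

\section{Proof of Theorem~\ref{thm-1.1}}\label{sect-2}
We fix notation in Section~\ref{sect-2.1} and introduce the universal functions in
Section~\ref{sect-2.2}. Section~\ref{sect-2.3} contains two divergence identities.
They are combined in Section~\ref{sect-2.4} into an exact formula for the excess
energy. The case of equality is settled in Section~\ref{sect-2.5}. We carry along
a parameter $m$ for use in Section~\ref{sect-4}; for Theorem~\ref{thm-1.1} it is zero.

\subsection{Notation}\label{sect-2.1}
Fix $\lambda\ge0$, $p>0$ and $|m|<1$ with $\lambda m=0$. Set
$$
a:=\frac1{\sqrt\lambda}\tanh\frac{\sqrt\lambda}{2p}\quad(\lambda>0),\qquad
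a:=\frac{1-m^2}{2p}\quad(\lambda=0)\,.
$$
Thus $\lambda a^2<1$. A \emph{configuration}, on $M$ or on $\R^d$, is a pair
$(f,v)$ where $f\in BV_{\rm loc}$ takes the values $\pm1$ and
$$
(\lambda-\Delta)v=f-m,\qquad|\lambda v|\le1\,.
$$
On $M$, such a $v$ exists for every $f$ if $\lambda>0$, the bound being the maximum
principle. If $\lambda=0$, it exists when $m$ is the mean value of $f$. By elliptic
regularity, $v\in W^{2,r}_{\rm loc}$ for all $r<\infty$, and so $v\in C^1$. Put
$$
H:=\nabla^2v,\quad s:=|\nabla v|,\quad n:=\nabla v/s,\quad y:=fv,\quad
w:=-f\Delta v=1-mf-\lambda y\,.
$$
Where $s=0$, let $n$ be any unit vector; the choice will not matter. Relative to
the splitting $\R n\oplus n^\perp$, write
\begin{equation}\label{eqn-2.a}
-fH=\begin{pmatrix}w-\tau&b^{\,t}\\ b&T\end{pmatrix},\qquad
\tau=\operatorname{tr}T\,.
\end{equation}
Up to sign, $T/s$ is the second fundamental form of the level sets of $v$.

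\subsection{The universal functions}\label{sect-2.2}
For $s\ge0$ define
\begin{gather*}
W(s):=\sqrt{1-\lambda(a^2-s^2)_+},\qquad V(s):=\frac{(a^2-s^2)_+}{1+W(s)},\qquad
\psi(s):=2\int_0^sV(r)\,dr,\\
j(s):=\frac{\psi(s)-s\psi'(s)}{sW(s)},\qquad k(s):=\frac1{s^2}\int_0^srj(r)\,dr,
\end{gather*}
with $j(0)=k(0)=0$. For a lamellar set of type $(p,0)$ and its potential of mean
zero, $a$ is the value of $s$ on the interface and $y=V(s)$. This is the origin of
$V$. The definitions give
\begin{equation}\label{eqn-2.b}
W=1-\lambda V,\qquad 2V-\lambda V^2=(a^2-s^2)_+,\qquad 2k+sk'=j\,.
\end{equation}
The function $\psi$ increases strictly on $[0,a]$ and is constant on $[a,\infty)$.
Near $0$ the functions $\psi/s$, $j$ and $k$ are smooth functions of $s^2$, and $j$
is continuous everywhere. Hence $\xi\mapsto\psi(|\xi|)\xi/|\xi|$ and
$\xi\mapsto k(|\xi|)$ are $C^1$ on $\R^d$.

\begin{lemma}\label{lem-2.1}
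\ \begin{enumerate}
\item The functions $j$, $k$ and $j-k-\frac14\lambda j^2$ are positive for $s>0$.
\item $(1-m^2)a^2-2p\psi(a)=(1-m^2)^3J_\lambda(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N:=\psi-s\psi'$ and $\epsilon:=1-\lambda a^2>0$. On $(0,a)$ we have
$W^2=\epsilon+\lambda s^2$ and $V'=-s/W$. Therefore
\begin{equation}\label{eqn-2.c}
N'=\frac{2s^2}W\quad\text{and}\quad(sW)'=\frac{\epsilon+2\lambda s^2}W\,.
\end{equation}
Thus $j(s)=N/(sW)$ is the average over $[0,s]$ of the increasing function
$2r^2/(\epsilon+2\lambda r^2)$ with respect to the positive measure $d(rW(r))$. It
follows that on $(0,a]$ the function $j$ is positive and increasing, and that
$\lambda j\le1$. Hence $0<k\le\frac12j$ and $j-k-\frac14\lambda j^2\ge\frac14j$ there.

For $s\ge a$ we have $j=\psi(a)/s$ and $s^2k=a^2k(a)+\psi(a)(s-a)$. So $j$ and $k$
are positive, and both $s^2(j-k)$ and $s^2j^2$ are constant. This proves
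Assertion~(1).

If $\lambda=0$, then $\psi(a)=\frac23a^3$ and both sides of Assertion~(2) equal
$\frac13(1-m^2)a^2$. If $\lambda>0$, then $m=0$. Equation~\eqref{eqn-2.c} gives
$\lambda N'=(sW)'-\epsilon/W$, and
$\int_0^ads/W=\lambda^{-1/2}\operatorname{artanh}(\sqrt\lambda\,a)=1/(2p)$. Hence
$\lambda\psi(a)=\lambda N(a)=a-\epsilon/(2p)$, and
$a^2-2p\psi(a)=(1-2pa)/\lambda=J_\lambda(p)$.
\end{proof}

\subsection{A weighted Bochner formula}\label{sect-2.3}
From now on $V$, $W$, $j$ and $k$ are evaluated at $s=|\nabla v|$. The vector field
$\Phi:=\psi(s)n$ is continuous, belongs to $W^{1,2}_{\rm loc}$, and satisfies
$|\Phi|\le\psi(a)$.

\begin{lemma}\label{lem-2.2}
For a configuration on $M$ we have:
\begin{enumerate}
\item $-f\Div\Phi=2Vw+Wj\tau$ almost everywhere.
\item $\displaystyle\int_Mjw\tau=\int_M\bigl\{(j-k)\tau^2+j|b|^2+k|T|^2
+k\Ric(\nabla v,\nabla v)\bigr\}$.
\end{enumerate}
\end{lemma}

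\begin{proof}
The chain rule and Equation~\eqref{eqn-2.a} give
$-f\Div\Phi=\psi'(w-\tau)+\psi\tau/s$, which is Assertion~(1).

For a smooth function $v$, Bochner's formula and the relation $\nabla s=Hn$ yield
\begin{align*}
\Div\{k\,(H\nabla v-\Delta v\,\nabla v)\}
={}&k\{|H|^2-(\Delta v)^2+\Ric(\nabla v,\nabla v)\}\\
&+sk'\{|Hn|^2-\Delta v\,H(n,n)\}\,.
\end{align*}
So the right hand side has integral zero. It is a quadratic polynomial in $H$ whose
coefficients are continuous functions of $\nabla v$, since $sk'$ vanishes at $s=0$.
By approximation in $W^{2,2}\cap C^1$, its integral is also zero for our $v$.
Equation~\eqref{eqn-2.a} gives
\begin{align*}
|H|^2-(\Delta v)^2&=\tau^2-2w\tau+2|b|^2+|T|^2,\\
|Hn|^2-\Delta v\,H(n,n)&=\tau^2-w\tau+|b|^2\,.
\end{align*}
Assertion~(2) follows because $sk'=j-2k$.
\end{proof}

\subsection{The remainder}\label{sect-2.4}
To a configuration on $M$ or on $\R^d$ we associate the measure
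$\cR:=\cR_\partial+\cR_0$, where
\begin{align*}
\cR_\partial:={}&\psi(a)|Df|-\Phi\cdot Df,\\
\cR_0:={}&\bigl\{(1-m^2)(s^2-a^2)_++\lambda(y-V+\tfrac12j\tau)^2
+(j-k-\tfrac14\lambda j^2)\tau^2\\
&\quad+j|b|^2+k|T|^2+k\Ric(\nabla v,\nabla v)\bigr\}\,dx\,.
\end{align*}
The measure $\cR_\partial$ is non-negative. By Lemma~\ref{lem-2.1}, so is each term
of $\cR_0$.

\begin{lemma}\label{lem-2.3}
Let $(f,v)$ be a configuration on $M$ with interface density $p$, and let
$I:=\int_M(|\nabla v|^2+\lambda v^2)$. Then
$$
(1-m^2)\bigl\{I-(1-m^2)^2J_\lambda(p)|M|\bigr\}=\cR(M)+2m\int_Mfj\tau\,.
$$
\end{lemma}

\begin{proof}
Integration by parts against $Df$ is valid for continuous $W^{1,1}$ fields, by
approximation. Since $f+m=f(1+mf)$, Lemma~\ref{lem-2.2}~(1) gives
$$
2\psi(a)P-\cR_\partial(M)=\int_M\Phi\cdot Df=-\int_M(f+m)\Div\Phi
=\int_M(1+mf)(2Vw+Wj\tau)\,.
$$
If $m=0$, then $w=1-\lambda y$, and Equation~\eqref{eqn-2.b} shows that
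\begin{align*}
s^2+\lambda v^2+2Vw&=a^2+(s^2-a^2)_++\lambda(y-V)^2,\\
Wj\tau&=jw\tau+\lambda(y-V)j\tau\,.
\end{align*}
If $\lambda=0$, then $W=1$ and $(1+mf)w=1-m^2$, while
$$
s^2+2V=a^2+(s^2-a^2)_+\quad\text{and}\quad(1+mf)j\tau=jw\tau+2mfj\tau\,.
$$
In either case we add $(1-m^2)I$, substitute Lemma~\ref{lem-2.2}~(2), and complete
the square in $y-V$. The result is
$$
(1-m^2)I+2\psi(a)P-\cR_\partial(M)=(1-m^2)a^2|M|+\cR_0(M)+2m\int_Mfj\tau\,.
$$
Now use $P=p|M|$ and Lemma~\ref{lem-2.1}~(2).
\end{proof}

In Theorem~\ref{thm-1.1} we may assume that $I_\lambda(\Omega)<\infty$. There is then
a configuration with $m=0$ and $I=I_\lambda(\Omega)$. The inequality follows from
\begin{equation}\label{eqn-2.d}
I_\lambda(\Omega)-|M|J_\lambda(p)=\cR(M)\,.
\end{equation}

\subsection{The case of equality}\label{sect-2.5}
Lamellar sets of type $(p,0)$ give equality by the definition of $J_\lambda$. The
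next lemma gives the converse and completes the proof of Theorem~\ref{thm-1.1}.

\begin{lemma}\label{lem-2.4}
If a configuration on $\R^d$ has $\cR=0$, then $\{f=1\}$ is lamellar of type $(p,m)$.
Moreover, $v$ depends only on the normal variable, and on the interface $\nabla v$ is
$a$ times the unit normal pointing into $\{f=1\}$.
\end{lemma}

\begin{proof}
We have $s\le a$ everywhere, and $b=0$ and $T=0$ almost everywhere on the open set
$U:=\{s>0\}$. Hence $j\tau=0$, and $y=V$ if $\lambda>0$. The set $U$ is not empty.
Otherwise $f=\lambda v+m$, which forces $\lambda>0$ and $y=1/\lambda>V(0)$.

On $U$ we have $\nabla n=(\Id-n\otimes n)H/s=0$. Let $U_0$ be a component of $U$, and
choose coordinates so that $n=e_1$ there. Then $v$, and with it $s$, is locally a
function of $x_1$ on $U_0$. If $x\in U_0$, the set of points of $U_0$ in the hyperplane
$x+e_1^\perp$ at which $s$ equals $s(x)$ is both open and closed in that hyperplane.
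Thus $U_0$ is the product of an interval with $\R^{d-1}$. Two such sets with
non-parallel normals would meet. So $\nabla v$ is everywhere parallel to $e_1$, and $v$
and $f$ are functions of $x_1$.

The jumps of $f$ form a discrete set. There is at least one, for if $f$ is constant,
then $v''=\lambda v-f+m$ has no non-constant solution on $\R$ with bounded derivative.
Since $\cR_\partial=0$, we have $v'=a$ at each upward jump and $v'=-a$ at each downward
jump. At a jump we also have $\lambda v=0$, because $\lambda|v|=\lambda V(a)=0$.

Suppose that there is an upward jump at $x_1=0$. Until the next jump,
$$
v'=\frac{\sinh(\sqrt\lambda(\frac1{2p}-x_1))}{\sqrt\lambda\cosh(\sqrt\lambda/(2p))}
\quad(\lambda>0),\qquad v'=a-(1-m)x_1\quad(\lambda=0)\,.
$$
This function decreases strictly and equals $-a$ at $x_1=(1+m)/p$. The next jump cannot
come earlier, since it requires $v'=-a$. It cannot come later, since $s\le a$. In the
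same way, a downward jump is followed by a jump at distance $(1-m)/p$. The same
reasoning applies in the direction of decreasing $x_1$.
\end{proof}

\section{Proof of Theorems~\ref{thm-1.2} and~\ref{thm-1.3}}\label{sect-3}
In Section~\ref{sect-3.1} we integrate Theorem~\ref{thm-1.1} and optimize the period.
Section~\ref{sect-3.2} shows that a small remainder forces a configuration to be locally
close to stripes. This is applied to large tori in Section~\ref{sect-3.3}.

\subsection{The optimal period}\label{sect-3.1}
For $p>0$ we have
$$
0\le J_\lambda(p)\le J_0(p)\quad\text{and}\quad
0\le\lambda^{-1}-J_\lambda(p)\le\min\{\lambda^{-1},2p\lambda^{-3/2}\}\quad(\lambda>0)\,.
$$
Hence $E$ is finite on $(0,\infty)$, and $E(p)\ge\sigma p-o(p)$ as $p\to\infty$. By
monotone convergence, $E(p)\to E(0)\in(-\infty,\infty]$ as $p\downarrow0$. For $c>0$,
the second derivative of $p\tanh(c/p)$ is $c^2p^{-3}\tanh''(c/p)<0$. So each
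$J_\lambda$ is strictly convex, the same is true of $E$, and $E$ has a unique minimizer
$p_*$.

If $E(0)=\infty$, then $\sigma_c=\infty$ and $p_*>0$. Otherwise
$$
\frac{E(p)-E(0)}p=\sigma-2\int\lambda^{-3/2}\tanh\frac{\sqrt\lambda}{2p}\,d\nu(\lambda)
$$
decreases to $\sigma-\sigma_c$ as $p\downarrow0$. Thus $p_*>0$ if and only if
$\sigma<\sigma_c$.

If $P=0$, then $\Omega$ is $\emptyset$ or $M$, and $\cE(\Omega)=|M|E(0)$. If $P>0$, then
\begin{equation}\label{eqn-3.a}
\frac{\cE(\Omega)}{|M|}-E(p_*)=\{E(p)-E(p_*)\}
+\int\Bigl\{\frac{I_\lambda(\Omega)}{|M|}-J_\lambda(p)\Bigr\}d\nu(\lambda)\,.
\end{equation}
Both expressions in braces are non-negative. The right hand side vanishes exactly when
$p=p_*$ and equality holds in Theorem~\ref{thm-1.1} for $\nu$-almost every $\lambda$.
This proves Theorem~\ref{thm-1.2}.\hfill\qed

\subsection{Compactness}\label{sect-3.2}

\begin{lemma}\label{lem-3.1}
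Fix $\lambda$. Let $(f_i,v_i)$ be configurations on $\R^d$ with parameters
$(p_i,m_i)\to(p,m)$, where $p>0$ and $|m|<1$. Suppose that $\cR_i(B_r)\to0$ for every
$r$. Then $|Df_i|$ and $|\nabla^2v_i|^2dx$ have locally bounded mass. Along a
subsequence, $f_i\to f$ in $L^1_{\rm loc}$ and $\nabla v_i\to\nabla v$ locally uniformly,
where $(f,v)$ is a configuration with $\cR=0$.
\end{lemma}

\begin{proof}
The first term of $\cR_0$ bounds $\nabla v_i$ in $L^2_{\rm loc}$, and $|\Delta v_i|\le2$.
If $\lambda=0$, subtract from $v_i$ its mean over $B_1$. Interior estimates then bound
$v_i$ in $W^{2,r}_{\rm loc}$ for every $r<\infty$. For a cutoff function $\varphi\ge0$,
$$
\psi_i(a_i)\int\varphi\,|Df_i|\le\int\varphi\,d\cR_i-\int f_i\Div(\varphi\Phi_i),
$$
so $f_i$ is bounded in $BV_{\rm loc}$. Pass to a subsequence along which $f_i\to f$ in
$L^1_{\rm loc}$, and $v_i\to v$ in $C^1_{\rm loc}$ and weakly in $W^{2,2}_{\rm loc}$.

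The fields $\Phi_i$ converge locally uniformly, so lower semicontinuity of the total
variation gives $\cR_\partial=0$. Clearly $s\le a$. Each of $\sqrt j\,b$, $\sqrt k\,T$
and $\sqrt\lambda(y-V+\frac12j\tau)$ is an affine function of $H$. Along the sequence, the
coefficients are locally bounded and converge in $L^2_{\rm loc}$; here we use
$j(0)=k(0)=0$. These three quantities therefore converge as distributions. They also tend
to $0$ in $L^2_{\rm loc}$, so they vanish in the limit. As $\tau=\operatorname{tr}T$, we
conclude that $\cR_0=0$.
\end{proof}

\subsection{Large tori}\label{sect-3.3}
Assertion~(1) of Theorem~\ref{thm-1.3} follows from Theorem~\ref{thm-1.2} and the
continuity of $E$, on using stripes whose density is the element of $(2/L)\Z$ nearest to
$p_*$.

For Assertion~(2), it suffices to show that every subsequence has a further subsequence
along which the conclusion holds. By Equation~\eqref{eqn-3.a}, $p_i\to p_*$, and
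$I_\lambda(\Omega_i)/|M_i|-J_\lambda(p_i)\to0$ in $L^1(\nu)$. Along a subsequence this
quantity tends to $0$ for some fixed $\lambda$. For that $\lambda$,
Equation~\eqref{eqn-2.d} gives $\cR_i(M_i)/|M_i|\to0$.

Let $\delta>0$. Lemmas~\ref{lem-2.4} and~\ref{lem-3.1} provide, by contradiction, a
$\vartheta>0$ such that
$$
|p_i-p_*|\le\vartheta\ \text{ and }\ \cR_i(B_{1/\vartheta}(x))\le\vartheta
\quad\Longrightarrow\quad\inf_S|(\Omega_i\triangle S)\cap B_R(x)|\le\delta\,.
$$
On any flat torus, Fubini's theorem gives
\begin{equation}\label{eqn-3.b}
\int_M\cR(B_r(x))\,dx=|B_r|\,\cR(M)\,.
\end{equation}
So the proportion of points $x\in M_i$ with $\cR_i(B_{1/\vartheta}(x))>\vartheta$ tends to
$0$. As $\delta$ is arbitrary, Theorem~\ref{thm-1.3} follows.\hfill\qed

\section{Proof of Theorem~\ref{thm-1.4}}\label{sect-4}
In this section $M$ is a flat torus and $\lambda=0$. The letters $c$ and $C$ denote positive
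constants which depend only on $d$. The last term in Lemma~\ref{lem-2.3} is linear in
$\tau$, whereas $\cR$ is quadratic. We shall show that the linear term cancels to first order.

\begin{lemma}\label{lem-4.1}
If $|m|\le c$, then $\bigl|\int_Mfj\tau\bigr|\le C\,\cR(M)$.
\end{lemma}

The cancellation takes place across the middle of each stripe, where $\nabla v$ vanishes
and $\cR$ gives no direct control of its direction. We recover this control in
Sections~\ref{sect-4.1} and~\ref{sect-4.2}. Section~\ref{sect-4.3} contains an estimate on
the interface. Lemma~\ref{lem-4.1} is proved in Section~\ref{sect-4.4}, and the theorem is
deduced in Section~\ref{sect-4.5}.

Both sides of Lemma~\ref{lem-4.1} are homogeneous of degree $d+2$ under dilations. Until
Section~\ref{sect-4.5} we therefore assume that $a=1$, and also that $|m|\le\frac12$. Then
\begin{equation}\label{eqn-4.a}
\begin{array}{llll}
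\psi=s-\frac13s^3,&j=\frac23s^2,&k=\frac16s^2&\text{for }s\le1,\\[3pt]
\psi=\frac23,&j=\frac23s^{-1},&k=\frac23s^{-1}-\frac12s^{-2}&\text{for }s\ge1.
\end{array}
\end{equation}

\subsection{Good points}\label{sect-4.1}
Let $\vartheta>0$ be small and suppose that $|m|\le\vartheta$. Call $x$ \emph{good} if
$\cR(B_{1/\vartheta}(x))\le\vartheta$. By Lemmas~\ref{lem-2.4} and~\ref{lem-3.1}, to each good
point we can attach a unit vector $e_0$ and a triangle wave $q$ in the direction $e_0$, with
slopes $\pm1$ and extreme values $\pm1$, such that
\begin{equation}\label{eqn-4.b}
\begin{gathered}
\|\nabla v-qe_0\|_{L^\infty(B_{10}(x))}+\|f+q'\|_{L^1(B_{10}(x))}=o(1),\\
|Df|(B_{10}(x))+\|H\|_{L^2(B_{10}(x))}\le C\,.
\end{gathered}
\end{equation}
Here $o(1)\to0$ as $\vartheta\to0$, uniformly over configurations and good points. We take
$\vartheta$ so small that this quantity is at most $\frac18$.

\begin{lemma}\label{lem-4.2}
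Let $\vartheta$ be small, let $x$ be good, and let $z:=\xi\cdot\nabla v$ for a constant unit
vector $\xi$.
\begin{enumerate}
\item Let $B$ be a ball of radius $\frac14$ centred at a point of $B_8(x)$ where
$|q|\le\frac12$. Then $\Delta z=\Div F$ in $B$, where $\int_B|F|^2\le C\,\cR(B)$.
\item If $1\le r\le4$, then
$\int_{B_r(x)}|\nabla z|^2\le C\int_{B_{r+1}(x)}z^2+C\,\cR(B_{r+1}(x))$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $B$ the slope $q'$ is constant and $s\le\frac78$. Hence $|Df|(B)\le C\cR_\partial(B)$. By
Equation~\eqref{eqn-4.b}, $f=-q'$ on at least half of $B$. The relative isoperimetric
inequality gives $\int_B|f+q'|^2\le C\cR(B)$. So Assertion~(1) holds with $F:=-(f+q')\xi$.

Caccioppoli's inequality on these balls bounds the part of $\int|\nabla z|^2$ which comes from
$\{|q|\le\frac12\}$. Elsewhere $\frac38\le s\le\frac98$, so $j$ and $k$ are bounded below. By
Equation~\eqref{eqn-2.a}, $H=\Delta v\,n\otimes n+O(|b|+|T|)$. Thus
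$|\nabla z|=|H\xi|\le C(|z|+|b|+|T|)$ there, and Assertion~(2) follows.
\end{proof}

\subsection{The direction of the stripes}\label{sect-4.2}
Set
$$
D_r(x):=\min_{|e|=1}\int_{B_r(x)}|\nabla v-(e\cdot\nabla v)e|^2\,.
$$

\begin{lemma}\label{lem-4.3}
If $|m|\le c$, then $\int_MD_3(x)\,dx\le C\,\cR(M)$.\end{lemma}

\begin{proof}
We first claim that for each $\delta>0$, all sufficiently small $\vartheta$ satisfy
\begin{equation}\label{eqn-4.c}
D_3(x)\le\delta D_5(x)+\vartheta^{-1}\cR(B_5(x))\quad\text{at every good point }x\,.
\end{equation}
Suppose that this fails for a sequence of configurations with $\vartheta_i\to0$. After a rigid
motion, $x=0$ and $e_1$ attains the minimum in $D_5(0)=:\varepsilon_i^2$. Then
$\varepsilon_i>0$ and $\cR_i(B_5)\le\vartheta_i\varepsilon_i^2$. By Equation~\eqref{eqn-4.b},
$\varepsilon_i\to0$, and along a subsequence $\nabla v_i\to q(x_1)e_1$ uniformly on $B_5$.

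Let $z_i:=\varepsilon_i^{-1}(0,\partial_2v_i,\dots,\partial_dv_i)$. By
Lemma~\ref{lem-4.2}~(2), this sequence is bounded in $W^{1,2}(B_4)$. We may assume that
$z_i\to z$ in $L^2(B_4)$. On compact subsets of $B_4\cap\{q\ne0\}$,
$$
|\nabla(z_i/s_i)|\le\varepsilon_i^{-1}|\nabla n_i|
\le C\varepsilon_i^{-1}(|b_i|+|T_i|)/s_i\to0\quad\text{in }L^2\,.
$$
Hence $z=q\gamma$, where the vector $\gamma\perp e_1$ is constant on each component of
$B_4\cap\{q\ne0\}$. By Lemma~\ref{lem-4.2}~(1), $z$ is harmonic near the hyperplanes
$\{q=0\}$. As $q$ is linear and non-constant there, $\gamma$ takes the same value on both
sides. So $\gamma$ is constant on $B_4$. Using the direction of $e_1+\varepsilon_i\gamma$ as a
competitor, we find
$$
D_3(0)\le\int_{B_3}|\nabla v_i-\partial_1v_i\,(e_1+\varepsilon_i\gamma)|^2
=\varepsilon_i^2\int_{B_3}|z_i-\partial_1v_i\,\gamma|^2=o(\varepsilon_i^2)\,.
$$
This contradicts $D_3(0)>\delta\varepsilon_i^2$, and proves Equation~\eqref{eqn-4.c}.

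Next we show that at a good point, with $C_0$ independent of $\vartheta$,
\begin{equation}\label{eqn-4.d}
D_5(x)\le C_0\int_{B_6(x)}D_3(\tilde x)\,d\tilde x\,.
\end{equation}
Cover $B_5(x)$ by a fixed number of unit balls centred in $B_5(x)$. In each, choose a point
$x_\alpha$ at which $D_3$ does not exceed its mean over that ball. Let $e_\alpha$ attain the
minimum in $D_3(x_\alpha)$. If two of the unit balls meet, then
$B_3(x_\alpha)\cap B_3(x_{\alpha'})$ contains a unit ball, on which $\int s^2\ge c$ by
Equation~\eqref{eqn-4.b}. The triangle inequality for angles between lines gives
$$
|e_\alpha\otimes e_\alpha-e_{\alpha'}\otimes e_{\alpha'}|^2
\le C\{D_3(x_\alpha)+D_3(x_{\alpha'})\}\,.
$$
The cover is connected and $s\le\frac98$ on it. So any one of the $e_\alpha$ is a competitor
which yields Equation~\eqref{eqn-4.d}.

Take $\delta:=(2C_0|B_6|)^{-1}$ and fix $\vartheta$ accordingly. By Equation~\eqref{eqn-3.b},
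the points which are not good form a set of measure at most $C\cR(M)$. At every point,
$D_3(x)\le\int_{B_3(x)}s^2\le C+C\cR(B_3(x))$. Integrating Equations~\eqref{eqn-4.c}
and~\eqref{eqn-4.d} over the good points therefore gives
$\int_MD_3\le\frac12\int_MD_3+C\cR(M)$.
\end{proof}

\subsection{The gradient on the interface}\label{sect-4.3}

\begin{lemma}\label{lem-4.4}
$\int_{\{s\le2\}}(s-1)^2|Df|\le C\,\cR(M)$.
\end{lemma}

\begin{proof}
For $s\le1$ we have $\psi(1)-\psi(s)\ge\frac23(1-s)^2$, so $\cR_\partial$ controls this part of
the integral. Choose a function $h\ge0$ of class $C^{1,1}$, supported in $[1,3]$, with
$h(s)=(s-1)^2$ on $[1,2]$. On $\{s\ge1\}$ we have $\cR_\partial=\frac23(|Df|-n\cdot Df)$.
Integrating by parts as in Section~\ref{sect-2}, we get
\begin{align*}
\int_Mh(s)|Df|&\le C\cR(M)+\int_Mh(s)\,n\cdot Df
=C\cR(M)+\int_M\{h'(w-\tau)+h\tau/s\}\\
&\le C\cR(M)+C\int_{\{1\le s\le3\}}\{(s-1)+\tau^2\}\le C\cR(M)\,.\qedhere
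\end{align*}
\end{proof}

\subsection{The proof of Lemma~\ref{lem-4.1}}\label{sect-4.4}
Fix a small $\vartheta$ depending only on $d$. Let $\eta$ be a smooth probability density which
is positive on $B_1$ and vanishes elsewhere, and let $Z:=\eta*(\nabla v\otimes\nabla v)$. Let $x$
be good, and let $e$ attain the minimum in $D_3(x)$. By Equation~\eqref{eqn-4.b}, $D_3(x)$ is
small. The function $\zeta:=\eta*(e\cdot\nabla v)^2$ is bounded in $C^1(B_1(x))$ and bounded
below by $c$ there. Moreover,
$$
Z/\zeta=e\otimes e+O(D_3(x)^{1/2})\quad\text{in }C^1(B_1(x))\,.
$$
So the largest eigenvalue of $Z$ is simple on $B_1(x)$. The corresponding rank one projection
$\Pi$ is smooth and satisfies
\begin{equation}\label{eqn-4.e}
|\Pi-e\otimes e|+|\nabla\Pi|\le CD_3(x)^{1/2}\quad\text{on }B_1(x)\,.
\end{equation}
Put
$$
Y:=(\Id-\Pi)\nabla v\quad\text{and}\quad\omega:=|\nabla\Pi|+|Y|+|(\Id-\Pi)H|\,.
$$
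Equations~\eqref{eqn-4.b} and~\eqref{eqn-4.e}, together with Lemma~\ref{lem-4.2}~(2) for
$\xi\perp e$, give
\begin{equation}\label{eqn-4.f}
\int_{B_1(x)}\omega^2+\int_{B_1(x)}|\nabla\Pi|^2|Df|\le C\{D_3(x)+\cR(B_3(x))\}\,.
\end{equation}

Choose a smooth function $\chi:M\to[0,1]$ with $|\nabla\chi|\le C$ such that $\chi=0$ within
distance $\frac12$ of the points which are not good, and $\chi=1$ at distance at least $2$ from
them. Where $\chi\ne1$ we have $\cR(B_{3+1/\vartheta}(x))>\vartheta$. Use
Equation~\eqref{eqn-3.b}, integrate Equation~\eqref{eqn-4.f} over the good points, and apply
Lemma~\ref{lem-4.3}. This shows that
\begin{equation}\label{eqn-4.g}
|\{\chi\ne1\}|+\int_M\chi\,\omega^2+\int_M\chi|\nabla\Pi|^2|Df|\le C\,\cR(M)\,.
\end{equation}
We write $\equiv$ for equality up to an error of at most $C\cR(M)$. On the support of $\chi$, the
quantities $s$, $Y$ and $\nabla\Pi$ are bounded. By Equation~\eqref{eqn-4.g}, the terms below
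which contain $\nabla\chi$ are therefore $\equiv0$.

Equation~\eqref{eqn-4.a} gives $j^2\le j-k$. Hence
$\int(1-\chi)j|\tau|\le|\{\chi\ne1\}|+\int j^2\tau^2\equiv0$. On the support of $\chi$ we have
$j\le Cs^2$ and
$$
H=\Delta v\,\Pi+O(\omega),\qquad|n\otimes n-\Pi|\le C|Y|/s,\qquad
(n\otimes n-\Pi):\Pi=-|Y|^2/s^2\,.
$$
Consequently
$$
fj\tau=-j(\Id-n\otimes n):H=-j(\Id-\Pi):H+O(\omega^2)\,.
$$
Now $(\Id-\Pi):H=\Div Y+\nabla v\cdot\Div\Pi$. The function $j$ is Lipschitz, and
$Y\cdot\nabla s=Y\cdot(\Id-\Pi)Hn=O(\omega^2)$. An integration by parts thus gives
$\int\chi j\Div Y\equiv0$.

Let $X:=(2\Pi-\Id)\Div\Pi$. Writing locally $\Pi=u\otimes u$ with $|u|=1$, we have
$$
X=(\Div u)u-\nabla_uu\quad\text{and}\quad
\Div X=(\Div u)^2-\operatorname{tr}\bigl((\nabla u)^2\bigr)\,.
$$
So $|X|\le C|\nabla\Pi|$ and $\Div X=O(\omega^2)$. Also
$\nabla v\cdot(X-\Div\Pi)=-2Y\cdot\Div\Pi=O(\omega^2)$. Combining these observations, we obtain
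$$
\int_Mfj\tau\equiv-\int_M\chi\,j\,\nabla v\cdot X\,.
$$

Finally, let $\kappa:=s^2k(s)-k(1)$. Its derivative in $s$ is $sj$, and $|\kappa|\le C|s-1|$. On
the support of $\chi$,
$$
\nabla\kappa=jH\nabla v=j\,\Delta v\,\nabla v+O(\omega)\,.
$$
Since $(f+m)\Delta v=-(1-m^2)$, it follows that
\begin{align*}
(1-m^2)\int_Mfj\tau&\equiv\int_M\chi(f+m)\nabla\kappa\cdot X\\
&=-\int_M(f+m)\kappa\Div(\chi X)-\int_M\chi\kappa\,X\cdot Df\,.
\end{align*}
The first integral in the last line is $\equiv0$ by Equation~\eqref{eqn-4.g}. The second is
$\equiv0$ by the Cauchy--Schwarz inequality, Equation~\eqref{eqn-4.g} and
Lemma~\ref{lem-4.4}.\hfill\qed

\subsection{Conclusion}\label{sect-4.5}
Choose $m_0$ so that Lemma~\ref{lem-4.1} applies and $2m_0C\le\frac12$. For $|m|\le m_0$,
Lemma~\ref{lem-2.3} gives
\begin{equation}\label{eqn-4.h}
\|f-m\|_{\dot H^{-1}}^2-\frac{(1-m^2)^2}{12p^2}\,|M|\ge\tfrac12\cR(M)\,.
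\end{equation}
This proves the first inequality of Theorem~\ref{thm-1.4}. If equality holds, then $\cR=0$, and
$\Omega$ is lamellar by Lemma~\ref{lem-2.4}. Conversely, for a lamellar set, $v'$ is piecewise
linear between the values $\pm a$. The mean of $|\nabla v|^2$ is then
$\frac13a^2=(1-m^2)^2/(12p^2)$, so equality holds.

The strictly convex function $\sigma p+(1-m^2)^2/(12p^2)$ attains its minimum
$\frac32\sigma p_m$ at $p=p_m$. This gives the statement about $\cE_m$. If
$\cE_m(\Omega_i)/|M_i|$ tends to that minimum, then Equation~\eqref{eqn-4.h} yields $p_i\to p_m$
and $\cR_i(M_i)/|M_i|\to0$. Lemmas~\ref{lem-2.4} and~\ref{lem-3.1} allow $m\ne0$, so the argument
of Section~\ref{sect-3.3} applies and completes the proof.\hfill\qed

\end{document}
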